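\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\bu}{\bullet}
\newcommand{\hd}[1]{\par\bigskip\textbf{#1}}
\newcommand{\Proof}{\par\smallskip\textbf{Proof.} }
\newcommand{\QED}{\hfill$\Box$\par}

\begin{document}
\sloppy
\title{Nijenhuis condition in families and monomial transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on any bundle of open manifolds every fibrewise almost complex structure is homotopic to one whose Nijenhuis tensor vanishes on all the fibres. The dimensions of the fibre and of the base are arbitrary. In particular, the space of complex structures on an open manifold surjects in homology onto the space of almost complex structures, and the same holds for the moduli spaces. The proof rests on a category of monomial transformations of $\C^n$ whose homology, up to degree $2n$, does not depend on the coefficients allowed in the monomials.
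\end{abstract}

\hd{1. Introduction.} Deformation theory studies a geometric structure through the families to which it belongs, and its ideal outcome is a moduli space carrying a universal family. With such families in view, Merkulov \cite{Me} examined the homotopy theory of the Nijenhuis equation $N_J=0$, which singles out complex structures among almost complex ones. He described its formal solutions as algebras over a minimal dg operad. Strohmayer \cite{St} proved that the underlying quadratic operad is Koszul, and Mill\`es \cite{Mi} found an operadic description of complex structures themselves. These results explain the algebra of the equation. They leave open how far it restricts the topology of a family: which bundles of almost complex manifolds are, up to homotopy, bundles of complex manifolds?

\smallskip

For closed fibres there are restrictions already in the case of a single four-manifold. For a single open manifold, that is, one without compact components, the question goes back to Gromov. The work of Gromov, Landweber \cite{La} and Adachi \cite{Ad} showed that there is no restriction up to real dimension six. Recently Qian and Tang \cite{QT} proved this in every dimension $2n$, after Samuelsen had treated dimension eight (see \cite{QT}). They show that each complex vector bundle of rank $n$ over a complex of dimension $\leq 2n-1$ is the normal bundle of a holomorphic Haefliger structure. This covers $k$-parameter families on a manifold of homotopy dimension $d$ when $d+k\leq 2n-1$, so for a general open manifold it allows no parameters. By Bott's vanishing theorem \cite{Bo}, the statement about vector bundles is false in dimensions above $2n+1$.

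\smallskip

In this paper we answer the question for all families of open manifolds. The main result is Theorem 5.5: {\em every fibrewise almost complex structure on a bundle of open manifolds is homotopic to a fibrewise integrable one.} The bundle is kept fixed, and the number of parameters is unlimited. Thus the Nijenhuis equation imposes no relations on characteristic classes of such families. If an open manifold has the homotopy type of a finite complex, its space of almost complex structures is a homotopy retract of its space of complex structures. This is the existence half of the parametric $h$-principle. We do not prove the uniqueness half, see 5.6.

\smallskip

Sections 2 and 3 add parameters to constructions of Haefliger \cite{Ha} and Landweber \cite{La}. Section 4 contains the main new ingredient, a computation of the homology of monomial transformations with rational exponents. The theorem is deduced in Section 5. There we use two ideas of Qian and Tang, the passage to fibrewise stable homotopy theory and the transfer from the normalizer of a maximal torus. Our use of toric charts was also suggested by their paper. We do not use their theorem, which is recovered when the base is a point.

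\hd{2. Haefliger structures with parameters.} Throughout $n\geq 1$. A {\em family}\, is a fibre bundle $\pi:Z\to P$ over a locally finite simplicial complex, with fibre a smooth manifold $M$ and structure group $\Diff(M)$. An object on $Z$ is called {\em smooth}\, if it is smooth along the fibres and all its fibre derivatives are continuous on $Z$. We write $T$ for the tangent bundle along the fibres. An almost complex structure on the family is a smooth endomorphism $J$ of $T$ with $J^2=-\Id$. It is {\em integrable}\, if
$$
N_J(X,Y)=[JX,JY]+J^2[X,Y]-J[X,JY]-J[JX,Y]
$$
vanishes on every fibre.

\hd{2.1. Definition.} Let $\Gamma_P$ be the groupoid of germs of homeomorphisms $(p,z)\mapsto(p,g(p,z))$ between open subsets of $P\times\C^n$ which are holomorphic in $z$. We give it the sheaf topology. Let $\pi:X\to P$ be a continuous map. A {\em cocycle $\xi$ on $X$ over $P$}\, consists of
\begin{itemize}
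\item[(i)] an open cover $\{U_i\}_{i\in\R}$ of $X$ such that each compact set meets finitely many $U_i$;
\item[(ii)] continuous maps $f_i:U_i\to\C^n$, called charts;
\item[(iii)] continuous maps $\gamma_{ij}:U_i\cap U_j\to\Gamma_P$ such that $\gamma_{ij}(x)$ takes $(\pi x,f_jx)$ to $(\pi x,f_ix)$, and $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$.
\end{itemize}
The Jacobian matrices of the $\gamma_{ij}$ define a complex vector bundle $\nu(\xi)$, the {\em normal bundle}. A {\em framing}\, is a trivialization of $\nu(\xi)$. A {\em concordance}\, is a cocycle on $X\times[0,1]$ over $P$.

\smallskip

Cocycles pull back along compatible maps of $X$ and $P$. Cocycles which agree on the intersections glue along a locally finite closed cover of $X$, and also along the preimage of such a cover of $P$. Two cocycles are {\em equivalent}\, if, up to relabelling, they are parts of one cocycle. On a $\sigma$-compact space equivalent cocycles are concordant. Indeed, if their labels are disjoint, we use the first over $[0,1)$ and the second over $(0,1]$. In general we pass through a copy with unused labels. Any concordance can also be regarded as a cocycle over $P\times[0,1]$.

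\hd{2.2. Classifying spaces.} For $q\geq0$ let $E_q$ be the simplicial set whose $j$-simplices are the cocycles on $\Delta^j\times\Delta^q$ over $\Delta^q$. Define $F_q$ in the same way using framed cocycles, and $B_q$ using continuous \v Cech cocycles with values in $\GL_n(\C)$. These are Kan complexes, because a simplex retracts onto its horns. We use the same letters for their realizations. As $q$ varies, we get simplicial spaces $F_\bu\to E_\bu\to B_\bu$.

Framed \v Cech cocycles form a principal bundle over $B_q$ with group $\Sing\Map(\Delta^q,\GL_n(\C))$. Its total space is contractible, since a framed \v Cech cocycle is equivalent to the trivial one. Its pullback to $E_q$ is $F_q$. Hence $F_q$ is the homotopy fibre of $E_q\to B_q$, all the structure maps of $B_\bu$ are weak equivalences, and
$$
B:=|B_\bu|\simeq B\GL_n(\C).
$$
Here and below $|X_\bu|$ is the homotopy colimit of a simplicial space.

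\hd{2.2.1. Lemma.} {\em The space $|F_\bu|$ is contractible.}

\Proof It suffices to show that for fixed $j$ the $j$-simplices of the $F_q$ form a contractible simplicial set in $q$. So let $S=\partial\Delta^q$, and consider a framed cocycle on $\Delta^j\times S$ over $S$. We have to extend it over $\Delta^q$.

Over a collar of $S$ we pull it back along a contraction of $\Delta^j$. This reduces the problem to a framed cocycle on $S$ over $S$. Let $\alpha_i(p)\in\GL_n(\C)$ express the framing in the $i$th chart, and let $\rho_i$ be a partition of unity subordinate to the cover. The germs
$$
\theta_k(p,z)=\sum_i\rho_i(p)\,\alpha_i(p)\bigl(\gamma_{ik}(p,z)-f_i(p)\bigr)
$$
vanish at $z=f_k(p)$, have derivative $\alpha_k(p)$ there, and satisfy $\theta_k\gamma_{kl}=\theta_l$. They give an equivalence with the cocycle which has the single chart $f=0$ and the tautological framing. We put the resulting concordance over a second collar, and extend by $f=0$ over the rest. \QED

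\hd{2.3. Remark.} The lemma says that the Nijenhuis equation is invisible to homotopy theory at the level of germs. To pass to a manifold $M$ one has to commute $|\ |$ with $\Map(M,-)$, which requires the connectivity of each $F_q$ to be about $2n$. We can prove only $(n-1)$-connectivity. We shall therefore construct another simplicial space mapping to $E_\bu$, whose fibres over $B$ are $(2n-2)$-connected and still have contractible realization.

\hd{3. From cocycles to complex structures.} We first make a cocycle smooth by thickening it. Apart from the parameters, this is the graph construction of \cite{Ha}; cf.\ also \cite{LM}.

\hd{3.1. Lemma.} {\em Let $\xi$ be a cocycle on a family $Z\to P$, let $V$ be a smooth complex vector bundle on $Z$, and let $\alpha:\nu(\xi)\to V$ be an isomorphism. There is a cocycle $\eta$ over $P$ on an open neighbourhood $W\subset V$ of the zero section with the following properties.
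\begin{itemize}
\item[(i)] Its charts $h_i$ are smooth, and their derivatives along the fibres of $V\to Z$ are complex linear isomorphisms. In particular $\nu(\eta)|_Z$ is identified with $V$.
\item[(ii)] With this identification, $\eta|_Z$ is concordant to $(\xi,\alpha)$.
\end{itemize}}

\Proof After refining the cover, we glue small neighbourhoods of the graphs of the $f_i$ in $U_i\times\C^n$ by representatives of the $\gamma_{ij}$. We get a space $\cG\to Z$ with a continuous section $s$. The coordinates $z_i$ on the factors $\C^n$ are the charts of a cocycle on $\cG$ whose pullback by $s$ is equivalent to $\xi$. Locally the gluing maps depend on $x\in Z$ only through $\pi x$. Hence smoothness makes sense on $\cG$, and the $z_i$ are smooth.

Let $\alpha_i(x):\C^n\to V_x$ express $\alpha$ in the $i$th chart, and let $\rho_i$ be a smooth partition of unity. The map
$$
\Psi_0=\sum_i\rho_i\,\alpha_i\,(z_i-f_i)
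$$
is defined near $s$ and is holomorphic on the fibres of $\cG\to Z$. Along $s$ it vanishes and has derivative $\alpha$. So it identifies a neighbourhood $\cG'$ of $s$ with a closed disc bundle in $V$. Define $\Psi_1$ by the same formula with $\alpha_i$ and $f_i$ replaced by smooth approximations, and put $\Psi_t=(1-t)\Psi_0+t\Psi_1$.

If the approximations are fine enough, $\Psi_t\Psi_0^{-1}$ is so $C^1$-close to the identity on every disc that it is an embedding whose image contains $0$ in its interior. Take for $W$ the interior of $\Psi_1(\cG')$, and put $h_i=z_i\Psi_1^{-1}$. The sections $\Psi_t^{-1}(0)$, together with the derivatives of $\Psi_t$ along them, give the concordance. \QED

\hd{3.2. Reminder on Gromov's theorem.} Let $M$ be an open manifold, $M'$ a manifold and $\Delta$ a simplex. Let ${\cal R}\subset\Delta\times J^1(M,M')$ be open and invariant under local diffeomorphisms of $M$. Then each continuous family of formal solutions of the relations ${\cal R}_p$, $p\in\Delta$, is homotopic through such families to a family of genuine solutions. If it is already genuine near $\partial\Delta$, the homotopy can be taken constant over $\partial\Delta$. This is the fibred form of the $h$-principle for open invariant relations; see \cite{Gr} and \cite[\S\S 6.2, 7.2]{EM}.

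\smallskip

We apply it to $(W,\eta)$ from Lemma 3.1. A formal solution is a map $\phi:Z\to W$ over $P$, together with a bundle map $\Phi$ covering $\phi$ from $T$ to the tangent bundle along the fibres of $W\to P$. Composing $\Phi$ with the $dh_i$ gives $\bar\Phi:T\to\phi^*\nu(\eta)$. We impose one of two open invariant conditions:
\begin{itemize}
\item[(a)] $\dim M=2n$, and $\bar\Phi$ is an isomorphism of real bundles;
\item[(b)] $\dim M=n$, and $\bar\Phi$ extends to a complex isomorphism $T\otimes\C\to\phi^*\nu(\eta)$.
\end{itemize}
The solution is genuine if $\Phi=d\phi$.

\hd{3.3. Proposition.} {\em Let $J$ be an almost complex structure on a family $Z\to P$ of open $2n$-manifolds. If $(T,J)$ is the normal bundle of a cocycle over $P$, then $J$ is homotopic to an integrable structure.}

\Proof Apply Lemma 3.1 to $V=(T,J)$. The zero section, with $\Phi$ identifying $T$ with the directions along the fibres of $V$, is a formal solution of (a).

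We make it genuine by 3.2, over one simplex after another. To prepare for this, pull all the data back along a self-map of $P$ which preserves each simplex $\sigma$ and, on a collar of $\partial\sigma$, factors through the projection to $\partial\sigma$. Such a map is built by induction on the skeleta. It is homotopic to the identity, so it changes neither $Z$ up to isomorphism nor $J$ up to homotopy. Now the relation is constant along the rays of each collar. A homotopy already constructed over $\partial\sigma$ therefore extends over $\sigma$ so that its final value is genuine near $\partial\sigma$, and 3.2 applies.

Let $(\phi_t,\Phi_t)$ be the resulting homotopy, and let $J_t$ be the pullback by $\bar\Phi_t$ of the complex structure of $\nu(\eta)$. Then $J_0=J$. On every fibre the maps $h_i\phi_1$ form a holomorphic atlas inducing $J_1$. \QED

\smallskip

For $q=0$ the next statement is Landweber's theorem \cite{La}.

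\hd{3.4. Proposition.} {\em Each $F_q$ is $(n-1)$-connected.}

\Proof Let $0\leq j\leq n-1$, $S=S^j\subset\R^n$ and $\Delta=\Delta^q$. We must extend a framed cocycle $\xi$ on $S\times\Delta$ over $\Delta$ to $D^{j+1}\times\Delta$. We may first change $\xi$ by a framed concordance.

\smallskip

{\em Step 1.} Pull $\xi$ back to $L\times\Delta$, where $L$ is an open tubular neighbourhood of $S$ in $\R^n$. Apply Lemma 3.1 with $V$ trivial, so that $W\subset L\times\Delta\times\C^n$. The zero section, with $\Phi$ the inclusion of $\R^n$ in the factor $\C^n$, is a formal solution of (b). By 3.2 it is homotopic to a genuine solution $\phi$. The cocycles $\phi_t^*\eta$, framed by the inverses of the complexifications of $\bar\Phi_t$, form a framed concordance. So we may assume $\xi=\phi^*\eta$.

Let $w_a(x,p)\in\C^n$ be the vector along the last factor whose image in $\nu(\eta)$ is $\sqrt{-1}$ times the image of $\partial\phi/\partial x_a$. Extend $\phi$ by
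$$
\phi(x+\sqrt{-1}\,y,p)=\phi(x,p)+\sum_a y_aw_a(x,p).
$$
On a neighbourhood $\Omega_0$ of $S$ in $\C^n$ the maps $h_i\phi(\cdot,p)$ are local diffeomorphisms. They define complex structures $J_p$ on $\Omega_0$, continuous in $p$ in the $C^\infty$ topology. At the points of $\Omega_0\cap\R^n$ each $J_p$ is the standard structure. The cocycle $\xi$ is the restriction of this atlas to $S\times\Delta$, and its framing is the standard framing of $T\Omega_0$.

\smallskip

{\em Step 2.} We claim that near $S$ there are $J_p$-holomorphic maps $u_p$ to $\C^n$, continuous in $p$, with $\|du_p-\Id\|<1$ on $S$. These conditions are convex in $u_p$. Using a partition of unity on $\Delta$, we may thus work near one point $p_0$.

The submanifold $\Omega_0\cap\R^n$ is totally real. Smooth functions on a totally real submanifold are $C^1$-limits, on compact sets, of functions holomorphic near it \cite{RS}. This gives a map $u$ with the required properties for $p=p_0$.

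The squared distance $\rho$ to $S$ is strictly $J_{p_0}$-plurisubharmonic near $S$. Take $\Omega=\{\rho<\epsilon\}$ so small that this holds, and $u$ is holomorphic, near $\bar\Omega$. For $p$ close to $p_0$ the function $\rho$ is uniformly strictly $J_p$-plurisubharmonic on $\bar\Omega$. Let $H_p\subset L^2(\Omega)$ be the closed subspace of $J_p$-holomorphic functions. H\"ormander's estimate \cite{Ho}, with a large multiple of $\rho$ as the weight, gives a constant $C$ independent of $p$ such that
$$
{\rm dist}(g,H_p)\leq C\,\|\bar\partial_pg\|_{L^2}\qquad\mbox{for } g\in C^\infty(\bar\Omega).
$$
Suppose $p_k\to p$. By Friedrichs' lemma each $f\in H_p$ is a limit of such functions $g$ in the graph norm of $\bar\partial_p$. Hence ${\rm dist}(f,H_{p_k})\to0$. On the other hand, weak limits of elements of $H_{p_k}$ lie in $H_p$.

Let $u_p$ be the componentwise orthogonal projection of $u$ to $H_p$. The two facts just proved show that any weak limit point $v$ of $u_{p_k}$ has components in $H_p$, and that $u-v\perp H_p$. Thus $u_{p_k}\to u_p$ weakly. By interior elliptic estimates the convergence is $C^\infty$ on compact subsets of $\Omega$. Since $u_{p_0}=u$, the claim follows.

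\smallskip

{\em Step 3.} By the claim, $\xi$ is equivalent to the cocycle with the single chart $(x,p)\mapsto u_p(x)$ and the framing $(du_p)^{-1}$. This framing is homotopic to the tautological one, and any continuous map $S\times\Delta\to\C^n$ extends to $D^{j+1}\times\Delta$. \QED

\hd{4. Category of monomial transformations.} Let $A$ be a $\Q$-vector space containing $\Q$, and put $A^n=A\otimes\Q^n$. In the application $A$ will be the space of functions of the parameters.

\hd{4.1. Definition.} The objects of the category $\cC(A)$ are the linearly independent subsets $\sigma\subset\Q^n$, including the empty one. A morphism $\tau\to\sigma$ is a pair
$$
(g,v),\qquad g\in\GL_n(\Q),\quad g\tau\subset\sigma,\quad v\in A^n/\Z\sigma ,
$$
where $\Z\sigma$ is the subgroup generated by $\sigma$. Composition is $(g',v')(g,v)=(g'g,\,v'+g'v)$. The category carries no topology.

\hd{4.1.1. Interpretation.} Complete each $\sigma$ to a basis of $\Q^n$, and write $w\in\C^n$ in this basis as $((w_a)_{a\in\sigma},w')$. The map
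$$
w\longmapsto\bigl((z_a)_{a\in\sigma},w'\bigr),\qquad z_a=\exp(2\pi\sqrt{-1}\,w_a),
$$
embeds $\C^n/\Z\sigma$ as a dense open subset of a copy $\C^n_\sigma$ of $\C^n$.

Let $A=\R$ and let $(g,v):\tau\to\sigma$ be a morphism. Then $w\mapsto gw+v$ induces a map $\C^n/\Z\tau\to\C^n/\Z\sigma$. For $a\in\tau$ the new coordinate $z_{ga}$ is $z_a$ times the exponential of an affine function of $w'$. The other new coordinates are independent affine functions of $w'$, or their exponentials. So the map extends to a local biholomorphism $\C^n_\tau\to\C^n_\sigma$. By density these extensions respect composition.

Now let $A_q$ be the space of continuous functions $\Delta^q\to\R$. In the same way a morphism of $\cC(A_q)$ gives a map $\Delta^q\times\C^n_\tau\to\Delta^q\times\C^n_\sigma$ all of whose germs lie in $\Gamma_{\Delta^q}$.

\hd{4.2. Reminder on homology with algebraic coefficients.} We need two known results. All groups in them are discrete.

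\smallskip

(i) {\em If $R$ is a non-trivial irreducible algebraic representation of $\GL_r$ over $\Q$, then $H_\bu(\GL_r(\Q),R)=0$.}

For $r\geq2$, Blasius, Franke and Grunewald \cite{BFG} computed the cohomology of $\SL_r(\Z[1/m])$ with coefficients in a complex algebraic representation. In any fixed degree, once $m$ has sufficiently many prime factors, it equals the continuous cohomology of $\SL_r(\R)$; cf.\ \cite{BY}. The latter vanishes for non-trivial irreducible coefficients, by Wigner's lemma. Dualizing and taking the union over $m$, we get $H_\bu(\SL_r(\Q),R)=0$ if $\SL_r$ acts non-trivially on $R$. Then (i) follows from the Hochschild--Serre spectral sequence. In the remaining case $R$ is a non-zero power of the determinant. The central element $2\cdot\Id$ acts on $R$ by a scalar different from $1$, and acts trivially on homology, so (i) holds again.

\smallskip

(ii) Write $\Q^n=\Q^r\oplus\Q^s$, and let $\fu={\rm Hom}(\Q^r,\Q^s)$ be the corresponding unipotent subgroup of $\GL_n(\Q)$. Let $S_\lambda$ be the irreducible $\GL_n$-module with highest weight $\lambda$, and let $\delta=(n-1,\ldots,1,0)$. Kostant's theorem \cite{Ko} says the following.

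{\em $H_i(\fu,S_\lambda)$ is the sum of the irreducible $\GL_r\times\GL_s$-modules with highest weights $\mu-\delta$. Here $\mu$ runs over the rearrangements of $\lambda+\delta$ which decrease on the first $r$ places, decrease on the last $s$ places, and have exactly $i$ inversions.}

Kostant's theorem concerns Lie algebra homology. For a rational vector group acting unipotently this agrees with group homology, both being computed by the Koszul complex.

\hd{4.3. Lemma.} {\em Let $H\subset\GL_n(\Q)$ be the subgroup fixing $s$ independent vectors, and let $r=n-s$. The projection $A^n\rtimes H\to H$ is an isomorphism on integral homology in degrees $\leq 2r$.}

\Proof For $j\geq1$ the group $H_j(A^n,\Z)=\wedge^j_\Q(A\otimes\Q^n)$ is a direct sum of modules $S_\lambda$, where $\lambda$ is a partition of $j$. The projection splits, so by the Hochschild--Serre spectral sequence it suffices to show that
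$$
H_i(H,S_\lambda)\neq0,\quad |\lambda|\geq1\qquad\Longrightarrow\qquad i+|\lambda|\geq 2r+1.
$$
This is clear for $r=0$, so let $r\geq1$. We have $H=\fu\rtimes\GL_r(\Q)$. By 4.2(i), some $H_{i'}(\fu,S_\lambda)$ with $i'\leq i$ contains the trivial $\GL_r$-module. By 4.2(ii), the corresponding rearrangement $\mu$ begins with $n-1,n-2,\ldots,n-r$.

Let $k$ be the number of entries of $\lambda+\delta$ greater than $n-1$. Since $\lambda_1\geq1$, we have $k\geq1$. Each of these entries forms an inversion with each of the first $r$ entries of $\mu$, so $i\geq i'=kr\geq r$. In the decreasing sequence $\lambda+\delta$ the entry $n-r$ stands in place $k+r$. Hence $\lambda_{k+r}=k\geq 1$, and so $|\lambda|\geq k+r\geq r+1$. \QED

\hd{4.4. Proposition.} {\em The inclusion $\cC(\Q)\subset\cC(A)$ induces an isomorphism on the integral homology of classifying spaces in degrees $\leq2n$.}

\Proof A linear retraction $A\to\Q$ gives a retraction of categories. It is therefore enough to prove that the relative homology vanishes in degrees $\leq2n$.

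Let $\cC_s(A)$ be the full subcategory of objects with at most $s$ elements. All objects $\sigma$ with exactly $s$ elements are isomorphic, and their endomorphisms are invertible. Let $G(A)$ be the automorphism group of one of them. There are no morphisms from $\sigma$ to $\cC_{s-1}(A)$. Hence $B\cC_s(A)$ is the homotopy pushout of
$$
B\cC_{s-1}(A)\longleftarrow \Lambda_{hG(A)}\longrightarrow BG(A),
$$
where $\Lambda$ is the classifying space of the category of arrows $\tau\to\sigma$ with $|\tau|<s$, and the middle term is its homotopy quotient.

Each such arrow is isomorphic to an arrow $(\Id,0):\tau\to\sigma$ with $\tau\subsetneq\sigma$. Between two of these there are morphisms only if $\tau\subset\tau'$, and then they form the set $\Z\sigma/\Z\tau'$. Consequently
$$
\Lambda\simeq\mathop{\rm hocolim}_{\tau\subsetneq\sigma}B(\Z\sigma/\Z\tau)
\simeq\mathop{\rm hocolim}_{\tau\subsetneq\sigma}(S^1)^{\sigma\setminus\tau}\simeq S^{2s-1},
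$$
the join of $s$ circles, which is empty for $s=0$. This space does not depend on $A$.

The group $G(A)$ preserves the orientation of $\Lambda$. Indeed, its subgroup $A^n/\Z\sigma$ is divisible, and an element $(g,0)$ acts as a permutation of the coordinates on the unit sphere of $\C^\sigma$. Thus $B\cC_s(A)/B\cC_{s-1}(A)$ is the Thom space of an oriented spherical fibration over $BG(A)$, whose restriction to $BG(\Q)$ is the corresponding fibration for $\Q$. By the Thom isomorphism, it remains to prove that
\begin{equation}\label{rel}
H_k\bigl(G(A),G(\Q)\bigr)=0\qquad\mbox{for } k\leq 2n-2s=2r.
\end{equation}

Let $H$ be the pointwise stabilizer of $\sigma$ in $\GL_n(\Q)$. Put $\hat G(A)=A^n\rtimes H$ and $G^0(A)=\hat G(A)/\Z\sigma$. The subgroup $\Z\sigma$ is central, and $G(A)/G^0(A)$ is the symmetric group ${\mathbb S}_s$. We get fibre sequences, natural in $A$,
$$
B\hat G(A)\to BG^0(A)\to K(\Z\sigma,2),\qquad BG^0(A)\to BG(A)\to B{\mathbb S}_s .
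$$
Lemma 4.3 gives the analogue of (\ref{rel}) for $\hat G$. The two relative Serre spectral sequences then give it for $G^0$ and for $G$. \QED

\hd{4.4.1. Remark.} Every stratum contributes the same bound. The Thom class accounts for $2s$ degrees, and Lemma 4.3 for $2r$. The first class allowed by that lemma has $i=r$ and $|\lambda|=r+1$. Its degree $2r+1$ is that of the Godbillon--Vey and Bott classes in the Gelfand--Fuks cohomology of formal vector fields in $r$ variables.

\hd{4.5. The monomial cocycle.} We now map $B\cC(A_q)$ to $E_q$. Let $Y_q$ be the realization of the semi-simplicial space whose $k$-simplices consist of
\begin{itemize}
\item natural numbers $i_0<\ldots<i_k$, which label the vertices;
\item a chain $\sigma_0\to\ldots\to\sigma_k$ in $\cC(A_q)$;
\item a continuous map $x_0:\Delta^q\to\C^n_{\sigma_0}$.
\end{itemize}
The maps $x_0$ carry the uniform topology. By 4.1.1 the chain takes $x_0$ to maps $x_l:\Delta^q\to\C^n_{\sigma_l}$, and the $0$th face replaces $x_0$ by $x_1$. The space of maps $x_0$ is contractible. Forgetting it gives Segal's unravelled classifying space \cite{Se}, so $Y_q\simeq B\cC(A_q)$, naturally in $q$.

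There is a tautological cocycle on $Y_q\times\Delta^q$ over $\Delta^q$. The set $U_i$ is the locus where the barycentric coordinate labelled $i$ is positive. For $i=i_l$ the chart is $f_i=x_l(p)$. The $\gamma_{ij}$ are the germs of the composites in the chain and their inverses. Pulling this cocycle back to singular simplices gives a map of simplicial objects $\Sing Y_\bu\to E_\bu$. In particular $Y:=|Y_\bu|$ is a space over $B$.

Let $\cN=(S^1)^n\rtimes{\mathbb S}_n$ be the normalizer of the diagonal torus in $U(n)$.

\hd{4.5.1. Corollary.} {\em
\begin{itemize}
\item[(i)] For every $q$, the map $Y_q\to Y$ is an isomorphism on integral homology in degrees $\leq2n$.
\item[(ii)] The standard map $B\cN\to B$ factors up to homotopy through $Y$.
\end{itemize}}

\Proof By Proposition 4.4 the simplicial abelian groups $H_k(Y_\bu)$ are constant for $k\leq2n$. The spectral sequence of a simplicial space gives (i).

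The automorphism group of the standard basis $\sigma$ in $\cC(A_q)$ is $(A_q/\Z)^n\rtimes{\mathbb S}_n$. This is the group of singular $q$-simplices of $\cN$, and it acts on $\C^n_\sigma$ linearly through $\cN\subset U(n)$. Consider the part of $Y_\bu$ formed by chains of such automorphisms with $x_0=0$. Its realization is equivalent to $B|\Sing\cN|\simeq B\cN$. The normal bundle on it is associated with the standard representation of $\cN$, which gives (ii). \QED

\hd{5. Families of Nijenhuis structures.} In 5.1--5.3 we work in the $\infty$-category of spaces. All fibres and pullbacks there are homotopy ones.

\hd{5.1. Reminder on simplicial spaces and stabilization.} Realization preserves a pullback $X_\bu\times_{C_\bu}X'_\bu$ if $C_\bu$ is homotopically constant, or if every $C_q$ is connected \cite[Appendix B]{BF}. It also preserves arbitrary products of levelwise connected simplicial spaces. Indeed, such a space is the classifying space of a bisimplicial group, and the diagonal commutes with products.

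For a space $X$ let $Q(X)$ be the fibre of the augmentation $\Omega^\infty\Sigma^\infty X_+\to\Omega^\infty\Sigma^\infty S^0$ over the unit. The functor $Q$ preserves realizations, and $Q(*)\simeq *$. A base point identifies $Q(X)$ with $\Omega^\infty\Sigma^\infty X$. By Freudenthal's theorem, if $X$ is $(n-1)$-connected then the fibres of the natural map $X\to Q(X)$ are $(2n-2)$-connected. For a space $X$ over $B$, we write $Q_B(X)$ for the result of applying $Q$ to each fibre.

\hd{5.2. Proposition.} {\em There is a map of simplicial spaces $\tilde E_\bu\to E_\bu$ such that the fibres $\tilde F_q$ of $\tilde E_q\to B$ are $(2n-2)$-connected and $|\tilde F_\bu|$ is contractible.}

\Proof The fibre $U(n)/\cN$ of $B\cN\to B$ is a closed manifold with Euler characteristic $1$. The fibrewise Becker--Gottlieb transfer \cite{BG}, followed by the augmentation, is thus a self-map of the sphere spectrum over $B$ of degree $1$ on each fibre. It is therefore invertible. Precomposing the transfer with its inverse, we get a section of $Q_B(B\cN)\to B$; cf.\ \cite[Proposition 3.1]{QT}. By 4.5.1(ii) this gives a section $B\to Q_B(Y)$. Using this section, define
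$$
\Theta_q=Q_B(Y_q)\times_{Q_B(Y)}B,\qquad \tilde E_q=E_q\times_{Q_B(E_q)}\Theta_q .
$$
In the second formula $\Theta_q$ maps to $Q_B(E_q)$ through $Q_B(Y_q)$. Both constructions are simplicial in $q$.

Fix $b\in B$, and denote fibres over $b$ by a superscript. By 4.5.1(i) the homology of the pair $(Y,Y_q)$ vanishes in degrees $\leq2n$. Since $B$ is simply connected, the lowest non-zero homology group of $(Y^b,Y^b_q)$ survives in the relative Serre spectral sequence. So the homology of this pair also vanishes in degrees $\leq2n$. Hence $Q(Y^b_q)\to Q(Y^b)$ is $2n$-connected, and $\Theta^b_q$ is $(2n-1)$-connected.

The fibres of $\tilde F_q\to\Theta_q^b$ are fibres of $F_q\to Q(F_q)$. They are $(2n-2)$-connected by Proposition 3.4 and 5.1. This proves the first assertion.

For the second, note that $|Y^b_\bu|\simeq Y^b$. Hence $|Q(Y^b_\bu)|\simeq Q(Y^b)$, and $|\Theta^b_\bu|$ is contractible. By Lemma 2.2.1, $|F_\bu|$ and $|Q(F_\bu)|$ are contractible as well. The spaces $Q(F_q)$ are connected, so
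$$
|\tilde F_\bu|\simeq|F_\bu|\times_{|Q(F_\bu)|}|\Theta^b_\bu|
$$
is contractible. \QED

\hd{5.3. Lemma.} {\em For any CW complex $K$ of dimension $\leq2n-1$, the map $|\Map(K,\tilde E_\bu)|\to\Map(K,B)$ is a weak equivalence.}

\Proof The fibre over $c:K\to B$ is $|L_\bu(K)|$, where $L_q(K)$ is the space of lifts of $c$ to $\tilde E_q$. We show by induction on $k=\dim K$ that it is contractible for every $c$. For $k=0$ the space $L_q(K)$ is a product of copies of the connected space $\tilde F_q$, and 5.1 applies.

For $k\geq1$, trivialize the fibrations over the $k$-cells. Then $L_q(K)$ is the pullback of
$$
L_q(K^{(k-1)})\longrightarrow\prod\Map(S^{k-1},\tilde F_q)\longleftarrow\prod\tilde F_q ,
$$
with products over the $k$-cells. Since $k-1\leq2n-2$, every factor of these products is connected. By 5.1 and the inductive hypothesis, all three terms have contractible realizations, and realization preserves the pullback. \QED

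\hd{5.4. Proposition.} {\em Let $Z\to P$ be a family whose fibre $M$ has the homotopy type of a complex of dimension $\leq2n-1$. Then every complex vector bundle of rank $n$ on $Z$ is the normal bundle of a cocycle over $P$.}

\Proof Represent $\tilde E_\bu\to E_\bu$ by a strict map of simplicial spaces. For a simplicial space $X_\bu$, let $D(X_\bu)$ be the simplicial set whose $q$-simplices are the pairs
$$
(a:\Delta^q\to P,\ \ u:a^*Z\to X_q)
$$
of continuous maps. The simplicial operators act on $\Delta^q$ and on $X_q$ simultaneously.

The simplicial set $D(X_\bu)$ maps to $\Sing P$. Over each simplex of $\Sing P$, a trivialization of $Z$ makes it a product. The fibre is the diagonal of the bisimplicial set $\Sing\Map(M,X_\bu)$, which is a model for $|\Map(M,X_\bu)|$. By Lemma 5.3 the map $D(\tilde E_\bu)\to D(B_\bu)$ is a weak equivalence over each simplex. Hence it is a weak equivalence.

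Let $\mathcal S$ be the simplicial set of pairs consisting of $a:\Delta^q\to P$ and a cocycle on $a^*Z$ over $\Delta^q$. Define $\mathcal V$ in the same way using \v Cech cocycles with values in $\GL_n(\C)$. Both are Kan complexes, again because a simplex retracts onto its horns. The spaces $E_q\times\Delta^q$ and $B_q\times\Delta^q$ carry tautological cocycles. Pulling these back by the maps $(u,\pi)$ from $a^*Z$ gives a commutative square
$$
\begin{array}{ccc}
D(\tilde E_\bu)&\longrightarrow&\mathcal S\\
\downarrow&&\downarrow\\
D(B_\bu)&\longrightarrow&\mathcal V .
\end{array}
$$

The given bundle is classified by a map $Z\to B_0$. This defines a section $\Sing P\to D(B_\bu)$, and hence a map $\Sing P\to\mathcal V$. By the square, this map factors through $\mathcal S$ in the homotopy category. Order the vertices of $P$ and regard it as a simplicial subset of $\Sing P$. By the Kan property, the factorization is represented by a simplicial map $P\to\mathcal S$ and a simplicial homotopy in $\mathcal V$.

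Gluing over the simplices, we obtain a map $h:P\times[0,1]\to P$ with $h_0=\Id$ and a vector bundle on $h^*Z$. At time $0$ this bundle is the given one. At time $1$ it is the normal bundle of a cocycle on $h_1^*Z$ over $P$. Finally, $h^*Z$ is isomorphic over $P\times[0,1]$ to $Z\times[0,1]$, by an isomorphism which is the identity at time $0$. This isomorphism carries the cocycle to one on $Z$ with the required normal bundle. \QED

\hd{5.5. Theorem.} {\em Let $Z\to P$ be a family of open manifolds over a locally finite simplicial complex. Every almost complex structure on this family is homotopic, through almost complex structures on the same family, to an integrable one.}

\Proof An open $2n$-manifold has the homotopy type of a complex of dimension $\leq2n-1$; see \cite[\S 4.3]{EM}. Apply Proposition 5.4 to the bundle $(T,J)$, and then Proposition 3.3. \QED

\smallskip

For a manifold $M$ let $\cI(M)\subset\cJ(M)$ be the spaces of complex and of almost complex structures, with the weak $C^\infty$ topology. Their homotopy quotients by $\Diff(M)$ are the corresponding moduli spaces, and each carries a universal family.

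\hd{5.5.1. Corollary.} {\em Let $M$ be an open manifold.
\begin{itemize}
\item[(i)] Both $\cI(M)\to\cJ(M)$ and $\cI(M)_{h\Diff(M)}\to\cJ(M)_{h\Diff(M)}$ are surjective on homology with any constant coefficients. In particular they are injective on cohomology with coefficients in a field.
\item[(ii)] If $M$ has the homotopy type of a finite complex, then $\cI(M)\to\cJ(M)$ has a right inverse in the homotopy category. Each component of $\cJ(M)$ then contains a complex structure $I$ such that $\pi_k(\cI(M),I)\to\pi_k(\cJ(M),I)$ is split surjective for all $k\geq1$.
\end{itemize}}

\Proof A map $P\to\cJ(M)$ is an almost complex structure on the trivial family $M\times P$. A map $P\to\cJ(M)_{h\Diff(M)}$ amounts to a map $P\to B\Diff(M)$ together with an almost complex structure on the induced family. By Theorem 5.5, in both cases the map can be deformed into the integrable locus. Every homology class is carried by a finite complex, which proves (i).

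In case (ii), $\cJ(M)$ has countably many components and countable homotopy groups. So there is a weak equivalence $P\to\cJ(M)$ with $P$ locally finite. We deform it into $\cI(M)$. \QED

\smallskip

As in \cite{Me}, call any endomorphism $J$ of the tangent bundle with $N_J=0$ a Nijenhuis structure. Theorem 5.5 supplies the one difficult case in the following classification.

\hd{5.5.2. Corollary.} {\em Let $O\subset\C$ be a non-empty open set which is invariant under conjugation and has convex components. The following are equivalent.
\begin{itemize}
\item[(i)] On every family of open manifolds, every smooth endomorphism of $T$ with spectrum in $O$ is homotopic, through such endomorphisms, to a fibrewise Nijenhuis structure.
\item[(ii)] The set $O$ is connected, or consists of two conjugate components.
\end{itemize}}

\Proof Assume (ii). Choose a locally constant function $c$ on $O$ which commutes with conjugation and maps each component into itself. For an endomorphism $J$ with spectrum in $O$, the path $(1-t)J+t\,c(J)$ has spectrum in $O$. Its end is either a constant real scalar, or $a+bJ'$ with $a,b$ real constants and $J'^2=-\Id$. A constant scalar is Nijenhuis. In the other case $N_{a+bJ'}=b^2N_{J'}$, and we apply Theorem 5.5 to $J'$.

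Suppose (ii) fails. Pick $a,b\in O$ in components which are neither equal nor conjugate. Let $M$ be the total space of the hyperplane bundle $\ell$ over $\C P^4$. Then $T_M\cong\ell\oplus T_{\C P^4}$, where both summands are pulled back to $M$. Let $J$ be multiplication by $a$ on the first summand and by $b$ on the second.

The splitting into spectral subbundles persists along any homotopy with spectrum in $O$. For a Nijenhuis structure these subbundles are integrable, by the splitting theorem \cite{BKM}. So (i) would give a foliation of real codimension $2$ with normal bundle $\ell$. Its class $p_1(\ell)^2=c_1(\ell)^4$ is non-zero in $H^8(M,\R)$. This contradicts Bott's theorem \cite{Bo} that the real Pontryagin ring of a normal bundle vanishes in degrees above twice the codimension. \QED

\hd{5.6. Remark.} We have not shown that $\cI(M)\to\cJ(M)$ is injective on homotopy groups. In particular, we do not decide whether homotopic complex structures on an open manifold can always be joined through complex structures. Our construction yields only cocycles which come from $\tilde E_\bu$. To treat arbitrary ones by the method of 5.3, one would need the spaces $F_q$ themselves to be highly connected. For $q=0$ this is predicted by the holomorphic Haefliger--Thurston conjecture (see \cite{QT}), which the argument above avoids.

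\end{document}
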